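# Maximal functions related to finite type surfaces in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to its boundary, the $L^p\to L^q$ range of the local maximal operator associated with an arbitrary smooth surface of finite type in $\mathbb R^3$. The range is given by two conditions: one tests the operator on ellipsoids, and the other tests the adjoints of its affine linearizations on ellipsoids. No homogeneity, convexity, analyticity or transversality is assumed. Weighted estimates for the global maximal operator follow.

## 1 Introduction

For a smooth surface $S\subset\mathbb R^3$ and a non-negative $\eta\in C_0^\infty(S)$, put
$$A_tf(y)=\int_Sf(y-tx)\eta(x)\,d\sigma(x),\qquad \mathcal M_{loc}f=\sup_{t\in[1,2]}|A_tf|,\qquad \mathcal Mf=\sup_{t>0}|A_tf|.$$
We assume that $S$ is of finite type, that is, no tangent plane has contact of infinite order with $S$.

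The $L^p$ theory is highly developed when no tangent plane passes through the origin. Ikromov–Kempe–Müller [IKM] settled the range $p>2$. For $p\le2$, the papers [BDIM, BIM] cover all analytic surfaces outside an exceptional class, and [BIM] conjectures that the critical exponent is decided by the contact of $S$ with ellipsoids. Without transversality there are the results of Zimmermann [Z], and sharp theorems for mixed homogeneous surfaces [BLMW, LW2].

The off-diagonal problem has been understood only for special surfaces. Schlag–Sogge [SS] and Lee [Le] treated spheres, and Li–Wang–Zhai [LWZ] treated cylinders. Li–Wang [LW] studied graphs of homogeneous polynomials. Their necessary and sufficient conditions agree except along one edge, and they name more general surfaces as the next problem. For a single average over a mixed homogeneous surface see [DZ, Sch], and for maximal functions over space curves see [BDH].

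In this paper we solve the problem for all surfaces of finite type, up to the boundary of the range.

### 1.1 $L^p\to L^q$ estimate of the local maximal operator

Let $U\subset S$ be open and relatively compact, and let $A^U_t$ be the average with $\eta$ replaced by $\chi_U$. Denote by $\mathfrak T(U)$ the set of $(\frac1p,\frac1q)$, $1\le p\le q\le\infty$, for which there is a constant $B$ with the following two properties.

**(T1)** For every ellipsoid $E$,
$$\Big\|\sup_{t\in[1,2]}A^U_t\chi_E\Big\|_q\le B|E|^{1/p}.$$

**(T2)** For every ellipsoid $E$, every affine function $t:E\to[1,2]$ and every $f\ge0$,
$$\int_EA^U_{t(y)}f(y)\,dy\le B|E|^{1/q'}\|f\|_p .$$

By duality, (T2) bounds the $L^{p'}$ norm of the adjoint of $f\mapsto A^U_{t(\cdot)}f$ applied to $\chi_E$. Both conditions concern only the measure of intersections of $S$ with ellipsoids. By Hölder's inequality, $\mathfrak T(U)$ is convex.

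Let $\Delta_0$ be the closed quadrilateral with vertices $(0,0)$, $(\frac23,\frac23)$, $(\frac23,\frac13)$, $(\frac35,\frac15)$. Interiors are taken relative to the half-plane $\frac1q\le\frac1p$, so they may contain diagonal points.

**Theorem 1.1.** *Let $\operatorname{supp}\eta\subset U$. Then $\mathcal M_{loc}$ maps $L^p$ to $L^q$ whenever $(\frac1p,\frac1q)$ is an interior point of $\mathfrak T(U)\cap\Delta_0$. Moreover, there is $c>0$ such that*
$$\|\mathcal M_{loc}f\|_q\lesssim\lambda^{-c}\|f\|_p\quad\text{if }\operatorname{supp}\hat f\subset\{|\xi|\sim\lambda\},\ \lambda\ge1.\tag{1.1}$$

**Theorem 1.2.** *Suppose that $\eta$ is bounded below by a positive constant on $U$. If $\mathcal M_{loc}$ maps $L^p$ to $L^q$, then $(\frac1p,\frac1q)\in\mathfrak T(U)$. If some tangent plane of $U$ misses the origin, then $\mathfrak T(U)\subset\Delta_0$.*

The last hypothesis fails only for pieces of cones with vertex at the origin. For these, $\mathcal M_{loc}$ is dominated by a single average over a larger piece of the cone. The two theorems and convexity give the following.

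**Corollary 1.3.** *(1) If $S$ is compact without boundary and $\eta=1$, then the type set of $\mathcal M_{loc}$ and $\mathfrak T(S)$ have the same interior.*

*(2) Let $x^0\in S$, and suppose that $S$ is not a cone with vertex $0$ near $x^0$. The set of exponents for which $\mathcal M_{loc}$ is bounded for some $\eta$ with $\eta(x^0)>0$ has the same interior as $\bigcup_{U\ni x^0}\mathfrak T(U)$.*

**Remark 1.4.** Condition (T2) cannot be dropped. A sphere meets an ellipsoid $E$ in area $O(|E|^{1/2})$, so it satisfies (T1) at $(\frac12,0)\notin\Delta_0$. The proof uses (T2) only when $q>3p/2$. In particular, for $p=q$ only (T1) is needed, in line with the conjecture of [BIM]. We do not decide what happens on the boundary of the range.

### 1.2 Weighted $L^p$-estimate of the global maximal operator

**Theorem 1.5.** *Let $(\frac1p,\frac1q)$ be as in Theorem 1.1, let $p<r<q$, and let $\omega\in A_{r/p}\cap RH_{(q/r)'}$. Then*
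$$\|\mathcal M\|_{L^r(\omega)\to L^r(\omega)}\lesssim\big([\omega]_{A_{r/p}}[\omega]_{RH_{(q/r)'}}\big)^{\max(\frac1{r-p},\frac{q-1}{q-r})}.$$

### 1.3 Organization of this paper

Section 2 states the estimate for a model surface, called a strip, and reduces it to Proposition 2.5. That proposition is proved in Section 3. In Section 4 we cut a general surface into strips and prove Theorem 1.1. Theorem 1.2 is proved in Section 5. The appendix contains a trilinear lemma and the proof of Theorem 1.5.

We use the broad–narrow method of Bourgain–Guth [BG] and the induction on scales of Bennett–Carbery–Tao [BCT]. Bilinear estimates were applied to the circular problem in [Le], and trilinear estimates to the cone multiplier in [LV]. Lemma 3.6 adapts ideas from the helical problem [KLO, BGHS, BDH] and from [MSS]. The decomposition of polynomial surfaces into boxes that become curved after rescaling appears in Li–Yang [LY]. The new ingredients are the arrangement of such boxes in few one-parameter families, and the comparison of each broad estimate with a single test.

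**Conventions.** We write $\alpha=1/p$, $\beta=1/q$ and $H\Phi=\det D^2\Phi$. By $\operatorname{hull}$ we mean the symmetric convex hull. A symmetric convex body $E$ is identified with its John ellipsoid; $E^\circ$ is its polar and $|\cdot|_E$ its norm. For an interval, $|I|$ is its radius.

In Sections 2 and 3, $\delta$ is the resolution and $K=\delta^{-\epsilon_1}$, where $\epsilon_1>0$ is chosen last. We write $A\lessapprox B$ for $A\le C'K^CB$ with $C$ independent of $\epsilon_1$, and $A\approx B$ if also $B\lessapprox A$. *Small* means at most $K^{-C}$, with $C$ large compared with the constants fixed earlier; *large* means the reciprocal of small. Kernels of size $O(\delta^N(1+|y|)^{-N})$ for every $N$ are *negligible* and are omitted. Statements about supports are understood in this sense.

We use three standard facts about polynomials of bounded degree.

- The Markov and Remez inequalities. In particular, a polynomial on $[-1,1]$ is $\approx$ its supremum outside $O(1)$ intervals of length $1/K$. We then say that it is so at *generic* points.
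- The area formula, with multiplicities bounded by Bézout's theorem.
- The Łojasiewicz inequality on compact semialgebraic sets of coefficients. Suppose that certain identities and a nondegeneracy assumption force a quantity to be nonzero. If the identities hold with small errors and the nondegeneracy is $\gtrapprox1$, then the quantity is $\gtrapprox1$. We call this *passing to the limit*.

## 2 $L^p\to L^q$ estimate for strips

For a polynomial $\Phi$ on $\mathbb R^2$ and an invertible matrix $M$, set
$$\Phi_{x,M}(z)=\frac{\Phi(x+Mz)-\Phi(x)-\nabla\Phi(x)\cdot Mz}{|\det M|\,|H\Phi(x)|^{1/2}}.$$

**Definition 2.1.** Fix $d,C_0,m$. Let $x(s),e(s)\in\mathbb R^2$ and $\Phi$ be polynomials of degree at most $d$. On $[-1,1]^2$ put
$$X(s,v)=x(s)+ve(s),\qquad\Gamma=(X,\Phi(X)).$$
The restriction of $\Gamma$ to $I\times[-1,1]$ is the *patch over $I$*. We call $\Gamma$ a *strip* if the following hold for some $\ell_0\in(0,1]$.

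**(S1)** Each of $|\det(X_s,X_v)|$ and $|H\Phi(X)|$ is positive and varies by at most a factor $C_0$.

**(S2)** For each $s$, with $M=(\ell_0x'(s),e(s))$, the polynomials $\Phi_{x(s),M}$ and $M^{-1}(X(s+\ell_0z,v)-x(s))$ have coefficients bounded by $C_0$.

**(S3)** $|\Gamma|\le C_0$, and the convex hull of the patch over $I$ contains a ball of radius $\delta^m/C_0$ whenever $|I|\ge\max(\ell_0,\delta^3)$.

Thus each patch of radius $\ell_0$ is an affine image of a uniformly curved surface.

Let $A_t^\Gamma f(y)=\int_{[-1,1]^2}f(y-t\Gamma)\,ds\,dv$ and $B_*=B(0,\delta^{m+3})$. Let $\mathfrak B$ be the least constant such that
$$\Big\|\sup_{t\in[1,2]}A^\Gamma_t\chi_E\Big\|_q\le\mathfrak B|E+B_*|^\alpha,\qquad\int_EA^\Gamma_{t(y)}\chi_\Sigma(y)\,dy\le\mathfrak B|\Sigma+B_*|^\alpha|E|^{1-\beta}\tag{2.1}$$
for all ellipsoids $E$, all affine $t:E\to[1,2]$ and all sets $\Sigma$. Fix a Schwartz function $\varphi\ge0$ with $\varphi(0)>0$ and $\hat\varphi$ supported in the unit ball, and let $\varphi_\delta=\delta^{-3}\varphi(\cdot/\delta)$.

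**Theorem 2.2.** *For $(\alpha,\beta)\in\Delta_0$ and $\epsilon>0$,*
$$\Big\|\sup_{t\in[1,2]}\int_{[-\frac14,\frac14]^2}(|f|*\varphi_\delta)(y-t\Gamma)\,ds\,dv\Big\|_q\lesssim\delta^{-\epsilon}\,\mathfrak B\,\|f\|_p .$$
*The constant depends only on $d,C_0,m,p,q,\epsilon$.*

**Sketch of the proof.** A broad–narrow argument in $s$ reduces matters to one subinterval and one frequency. After an affine normalization, the operator is a sum of boundedly many classes, each governed by a polynomial family of frequency boxes. We estimate the broad part of a class at a few exponents. On each region spanned by these exponents, one test dominates all the estimates at once.

The tests enter through the next lemma. Its sets are assumed not to grow by more than $K^C$ in volume when $B_*$ is added.

**Lemma 2.3.** *Let $E$ be a centered ellipsoid and $\mathcal U\subset[-1,1]^2$.*

*(i) If $\Gamma(\mathcal U)$ lies in a translate of $E$ and $u\in\mathcal U$, then $\mathfrak B\gtrapprox|\mathcal U||E|^{\beta-\alpha}(1+|\Gamma(u)|_E)^\beta$.*

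*(ii) Suppose that a patch of radius $\sigma$ is covered by $N$ translates of $E$. Let $\mathcal D$ be the supremum, over the patch, of the absolute determinants of three vectors chosen from $\Gamma$, $\sigma\Gamma_s$, $\Gamma_v$ and $E$. Then $\mathfrak B\gtrapprox\sigma N^{-1}|E|^{-\alpha}\mathcal D^\beta$.*

*(iii) Let $\mathcal E\subset\mathbb R^3\times[-\frac12,\frac12]$ be a centered ellipsoid, and let $\tau$ be the maximum of the last coordinate on $\mathcal E^\circ$. If $\Sigma$ contains $y-(t+\frac32)\Gamma(u)$ for all $(y,t)\in\mathcal E$ and $u\in\mathcal U$, then $\mathfrak B\gtrapprox|\mathcal U||\Sigma|^{-\alpha}(\tau|\mathcal E|)^\beta$.*

**Proof.** (i) The maximal function of $\chi_{5E}$ is at least $|\mathcal U|$ on $\bigcup_t(t\Gamma(u)+E)$.

(ii) For half of the parameters $u$, the point $\Gamma(u)$ lies in a translate that carries parameter measure $\gtrsim\sigma/N$. For such $u$, the maximal function of $\chi_{5E}$ is $\gtrsim\sigma/N$ at $t\Gamma(u)+z$, $z\in E$. By the area formula and the Remez inequality, these points fill volume $\gtrsim\mathcal D$.

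(iii) The midpoints of the vertical chords of $\mathcal E+(0,\frac32)$ form the graph of an affine function $t(y)$ over an ellipsoid of volume $\sim\tau|\mathcal E|$. There $A^\Gamma_{t(y)}\chi_\Sigma(y)\ge|\mathcal U|$. $\square$

### 2.1 Proof of Theorem 2.2

Let $\theta$ be small and let $\psi$ be a bump function on $[-\frac12,\frac12]$. After splitting the range of $v$ and recentering, which costs $\theta^{-1}$, we may use the density $\psi(s)\psi(v/\theta)$.

Build a tree of intervals with root $I_0=[-1,1]$. A node $I$ carries a smooth cutoff $\psi_I$ supported in its middle half. Its children $I'$ have radius $|I|/K$, and $\psi_I=\sum\psi_{I'}$. With a cutoff $\chi$ supported in $[\frac12,4]$ and equal to $1$ on $[1,2]$, put
$$A_If(y,t)=\chi(t)\iint f(y-t\Gamma(s,v))\,\psi_I(s)\psi(v/\theta)\,ds\,dv.$$
Let $p_\xi=\xi\cdot\Gamma$, and expand $p_\xi(s_I+|I|z,v)=\sum c_{ij}z^iv^j$ at the center $s_I$ of $I$. Define
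$$\|\xi\|_I^2=\sum_{(i,j)\ne(0,0)}c_{ij}^2,\qquad N_I(\xi)^2=\sum_{i\ge1,\ i+j\ge2}c_{ij}^2 .$$

**Lemma 2.4.** *(a) If $|I|\gtrapprox\ell_0$, then $\|\xi\|_I\lessapprox N_I(\xi)+|\nabla_{z,v}p_\xi|$ at every point of the patch.*

*(b) For fixed $\xi$ and $\Lambda$, the number of nodes of a given radius with $\|\xi\|_I\lessapprox\Lambda\lessapprox N_I(\xi)$ is $\lessapprox1$.*

**Proof.** (a) First let $|I|=\ell_0$ and use the coordinates of (S2). The tangential part of $\xi$ at the given point is $O(|\nabla p_\xi|)$. Up to an error of this size, the Hessian of $p_\xi$ is the normal part of $\xi$ times a bounded matrix of determinant $\sim\pm1$. One of the $zz$ and $zv$ entries of that matrix is $\gtrsim1$, which proves (a).

For larger $I$, this bounds the pure $v$-coefficients at one value of $s$. They change by $O(N_I)$ across $I$, and $|c_{10}|\lesssim|\partial_zp_\xi|+N_I$. Shrinking $I$ by a factor $K^C$ changes the constants only by powers of $K$.

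(b) The centers with $\|\xi\|_I\lessapprox\Lambda$ form $O(1)$ intervals. Every coefficient in $N_I$ is a multiple of $|I|\partial_sc_{ij}$ for some $(i,j)\ne(0,0)$. On an interval of length $L$, Markov's inequality therefore gives $N_I\lessapprox\Lambda|I|/L$. Hence $L\lessapprox|I|$. $\square$

To *normalize* $I$ means to rescale it to $[-1,1]$ and to apply a linear map, preserving the vertical direction, after which $\|\xi\|_I=|\xi|$. This preserves (S1) and (S2), with $\ell_0$ replaced by $\ell_0/|I|$. It multiplies operator norms and test constants by the same factor.

In these coordinates put
$$\nu=\Gamma_s\wedge\Gamma_v,\qquad\mathcal K=\sup\big|(\nu\cdot\Gamma_{ss})(\nu\cdot\Gamma_{vv})-(\nu\cdot\Gamma_{sv})^2\big|.$$
Call $I$ *terminal* if $\mathcal K\ge K^{-C_*}$. The constant $C_*$ is fixed after all other thresholds. By (S2), $|I|/\ell_0$ is large if $I$ is not terminal.

Let $1\le\lambda\lesssim\delta^{-1}$. Let $P$ be a multiplier whose symbol, in the normalized coordinates, is supported in $|\xi|\sim\lambda$ (in $|\xi|\lesssim1$ if $\lambda=1$) and is smooth at scale $K^{-C}\lambda$. Let $\Omega$ be the support of a symbol of the same kind that equals $1$ on that of $P$.

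If $I$ is terminal or $\lambda\le K^{C_*}$, put $\mathcal Nf=|A_IPf|$. Otherwise let $\mathcal Nf$ be the $D$-th largest of the numbers $|A_{I'}Pf|$, where $I'$ runs over the children and $D$ is a large constant. Define $\mathcal N^*g$ in the same way from the adjoint operators.

**Proposition 2.5.** *Let $(\alpha,\beta)\in\Delta_0$ and $\epsilon>0$.*

*(a) Suppose that $\alpha+\beta\le1$. If $|f|\lesssim1$, $\|f\|_1\lesssim G$ and $\|\chi_\Omega\hat f\|_2^2\lesssim\omega G$ with $\omega\le1$, then*
$$h\,|\{\sup_t\mathcal Nf>h\}|^\beta\lessapprox\delta^{-\epsilon}\,\mathfrak B\,G^\alpha\omega^\beta .$$

*(b) Suppose that $\alpha+\beta>1$. Let $g$ be Lebesgue measure on a set of measure $G$ in $\mathbb R^3$, lifted to the graph of a measurable function $t(y)\in[1,2]$. For dyadic $1\le\tau\le\delta^{-C}$, let $g_\tau$ be its smooth truncation to time frequencies $\lesssim\tau$. Then*
$$\|\mathcal N^*g\|_{p'}\lessapprox\delta^{-\epsilon}\,\mathfrak B\,G^{1-\beta}\omega^{1-\alpha},\qquad\omega=\sum_\tau(\tau G)^{-1}\|\chi_\Omega(\xi)\widehat{g_\tau}\|_2^2 .$$

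We now deduce Theorem 2.2. Let $\Pi_I$ be a smooth multiplier equal to $1$ for $N_I\le1$ and to $0$ for $N_I\ge2$. Put $H_I=A_I(1-\Pi_I)$. Then
$$H_I=\sum_{I'}A_{I'}(1-\Pi_I),\qquad A_{I'}(1-\Pi_I)=H_{I'}+A_{I'}(\Pi_{I'}-\Pi_I).$$

By Lemma 2.4(a) and integration by parts, frequencies for which $\|\xi\|_I/(1+N_I)$ is large are negligible for $A_I$ and for its children. Hence $1-\Pi_I$ may be replaced by a sum of $O(\log\frac1\delta)$ multipliers $P$ as above, with $N_I\gtrapprox\lambda$ on $\Omega$. In the same way $A_{I'}(\Pi_{I'}-\Pi_I)$ is a sum of operators $A_{I'}P$ with $\lambda\lessapprox1$ and $N_{I'}\gtrapprox1$ on $\Omega$. The single term $A_{I_0}\Pi_{I_0}$ also involves only $\lambda\lessapprox1$.

With $D_1=CD\log\frac1\delta$, we have pointwise
$$|H_If|\le D_1\max_{I'}|A_{I'}(1-\Pi_I)f|+CK\cdot\big(D_1\text{-th largest of the }|A_{I'}(1-\Pi_I)f|\big).$$
By pigeonholing in $\lambda$, the last term is $\lessapprox\sum_\lambda\mathcal Nf$.

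Iterate, stopping at terminal nodes. Since $N_I(\xi)\lesssim|I||\xi|$, the operator $H_I$ vanishes on frequencies $|\xi|\le1/\delta$ once $|I|\le\delta^{3/2}$. So there are $O(1/\epsilon_1)$ steps, and
$$|A_{I_0}f|\lessapprox\max_{I,P}\mathcal Nf$$
for $f$ with such frequencies. The same argument applies to the adjoint.

By Lemma 2.4(b), the sets $\Omega$ overlap $\lessapprox1$ times. Also $\|g_\tau\|_2^2\lesssim\tau G$. Hence in both parts of Proposition 2.5 the numbers $\omega$ have sum $\lessapprox1$. Sum the $q$-th powers in (a), for $f$ a mollified indicator function, or the $p'$-th powers in (b). This gives a restricted weak type estimate with constant $K^C\delta^{-\epsilon}\mathfrak B$.

The operator is local at unit scale and its input is locally constant at scale $\delta$, so only $O(\log\frac1\delta)$ level sets matter. The strong estimate follows on taking $\epsilon_1$ small. $\square$

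## 3 Proof of Proposition 2.5

We normalize $I$ and write $\Gamma=o+\Gamma_0$, where $\Gamma_0(0,0)=0$. The coefficients of $\Gamma_0$ are bounded and span $\mathbb R^3$ uniformly. Put $\tau_0=1+|o|$. Lemma 2.3(i) with a ball gives
$$\mathfrak B\gtrapprox\tau_0^\beta.\tag{3.1}$$
All test sets below are built from convex bodies containing a ball of radius $K^{-C}/\lambda$. They are therefore admissible, by (S3).

The shear $y\mapsto y-to$ removes $o$ from the averages and preserves space-time norms. Thus $o$ matters only through Bernstein's inequality: if $F$ has time frequency $\lessapprox\tau$, then $\|\sup_t|F|\|_r^r\lessapprox\tau\|F\|_r^r$.

For part (a), we say that $\mathcal N$ *has the bound $C$* at a point $(\alpha,\beta)$ with $\alpha\le\frac12$ if
$$h|\{\sup_t\mathcal Nf>h\}|^\beta\lessapprox C(\omega G)^\alpha,$$
and at $(1,0)$ if $\mathcal Nf\lessapprox CG$. Since $\beta\le\alpha$, a geometric mean of such inequalities gives (a), with the corresponding mean of the constants in place of $\mathfrak B$. We use the triangles
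$$\Delta^1=\big[(0,0),(\tfrac12,\tfrac14),(1,0)\big],\quad\Delta^2=\big[(\tfrac12,\tfrac12),(\tfrac12,\tfrac14),(1,0)\big],\quad\Delta^3=\big[(0,0),(\tfrac12,\tfrac14),(\tfrac12,\tfrac12)\big].$$

For part (b), suppose that $\|F\|_2^2\lessapprox a^2\tau\omega G$ and $|F|\lessapprox\min(\mathfrak m,kG)$. Then
$$\|F\|_{p'}\lessapprox(a^2\tau)^{1-\alpha}\,\mathfrak m^{\alpha+\beta-1}k^{\alpha-\beta}\,G^{1-\beta}\omega^{1-\alpha}.\tag{3.2}$$

**The terminal case.** If $I$ is terminal, (S1) shows that the Gaussian curvature is $\approx1$ everywhere. The operator $A_IP$ then has kernel $\lessapprox\lambda$, multiplier $\lessapprox\lambda^{-1}$ and time frequency $\lessapprox\lambda\tau_0$. By the Strichartz estimate [St], its $L^2(\mathbb R^3)\to L^4(\mathbb R^4)$ norm is $\lessapprox\lambda^{-1/2}$. These facts are trivial if $\lambda\lessapprox1$.

Apart from the factor $\tau_0^\beta$, they give $\lambda^{\alpha-3\beta}$ on $\Delta^1$, $\lambda^{2\alpha-\beta-1}$ on $\Delta^2$, and $1$ on $\Delta^3$. For $\alpha+\beta>1$ they give $\lambda^{3\alpha-2}$, by (3.2) with $\mathfrak m=\lambda\tau_0$. All these exponents are non-positive on $\Delta_0$, so (3.1) finishes this case.

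From now on $I$ is not terminal and $\lambda$ is large.

### 3.1 Geometry of a normalized strip

Put
$$\gamma=\Gamma(\cdot,0),\quad R=\Gamma_v(\cdot,0),\quad r=\sup|\nu(\cdot,0)|,\quad n=\nu(\cdot,0)/r,\quad b=\gamma'\wedge\gamma'',\quad\Delta=\mathcal K^{1/2}/r.$$
Call $s$ *good* if it is generic for the boundedly many polynomials that occur in Lemmas 3.1 and 3.2. All but $O(1)$ children consist of good points. Call the strip *thin* if $r$ is small.

**Lemma 3.1.** *At good points the following hold.*

*(a) $|n|\approx1$, $|\nu|\lessapprox r$, $|\Gamma_v|+\ell_0+\Delta\lessapprox r^{1/2}$ and $|\Gamma_{vv}|\lessapprox r$.*

*(b) The nonconstant Taylor coefficients of the patch of radius $\ell_0$ lie in $K^C\operatorname{hull}(\ell_0\gamma',R,\ell_0\Delta n)$.*

*(c) $|n\wedge n'|\approx1$.*

*(d) If the strip is thin, then $|\det(\gamma',\gamma'',\gamma''')|\approx1$ and $|b\cdot\gamma|\approx\tau_0$. Otherwise $|n\cdot\gamma''|\approx1$.*

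**Proof.** Let $r_0\sim|\det(X_s,X_v)|$, so that $r_0\lesssim r$. We first show that $|e|+\ell_0\lessapprox r_0^{1/2}$. This is clear if $r_0\gtrsim1$.

In the limit $r_0=0$ we have $\det(x',e)=\det(e',e)=0$. If $e\not\equiv0$, this puts $X$ in a line, contrary to the normalization. So $e\equiv0$ and $x$ is not straight. Hence $|\det(x',x'')|\approx1$ once $r_0$ is below a fixed constant.

Write $e=c_1x'+c_2x''$. Then $|c_2|+|c_2'|\lessapprox r_0$, and
$$\det(e,e')=c_1^2\det(x',x'')+O(K^Cr_0).$$
So $|c_1|\lessapprox r_0^{1/2}$. Also (S2) gives $\ell_0^2|\det(x',x'')|\lesssim r_0$. This proves the claim.

Put $\Lambda=r/r_0$. At $v=0$, the vector $\nabla\Phi(X)$ and its $s$-derivative are $O(\Lambda)$. The matrix $h=(D^2\Phi(X_i,X_j))$ has determinant $\sim\pm\Delta^2\Lambda^2$, and its entries satisfy
$$|h_{ss}|\lesssim\Lambda,\qquad|h_{sv}|\lesssim\Lambda|e|,\qquad|h_{vv}|\lesssim\ell_0\Delta\Lambda,$$
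the last by (S2). Thus $\Delta^2\lessapprox\ell_0\Delta+r_0$, and $\Delta\lessapprox r_0^{1/2}$.

By (S2), the coefficients in (b) lie in $C\operatorname{hull}(\ell_0\gamma',R,\ell_0\Delta\Lambda e_3)$. The dual basis of these three vectors has length $\lessapprox1/(\ell_0\Delta)$. So this body contains $K^{-C}\operatorname{hull}(\ell_0\gamma',R,\ell_0\Delta n)$, which has comparable volume. This proves (b).

The cross product of two vectors of a body $E$ lies in $C|E|E^\circ$, so $|\nu|\lessapprox r$. Also $|\Gamma_{vv}|\lesssim\ell_0\Delta\Lambda\lessapprox r$, and $R=c_1\gamma'+O(K^Cr)$ unless $r_0\gtrsim1$. This proves (a). In particular $\Delta^6\lessapprox\mathcal K$. So $\Delta$, like $\ell_0$, is as small as we please when $C_*$ is large.

For (c), note that $n\cdot\gamma'=0$ and $|n\cdot(\Gamma(s,v)-\gamma(s))|\lessapprox\ell_0$. If $n$ had constant direction in the limit, $\Gamma$ would be planar.

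If the strip is thin, $\Gamma_v$ is small, so $\gamma-o$ spans $\mathbb R^3$ and its torsion does not vanish identically. Then $(b,b\cdot(\gamma-o))$ spans $\mathbb R^4$, which gives $|b\cdot\gamma|\approx\tau_0$. Otherwise $|\gamma'\wedge R|\approx1$, while $|n'\cdot R|=|n\cdot R'|\lessapprox\Delta$. By (c), $|n\cdot\gamma''|=|n'\cdot\gamma'|\approx1$. $\square$

The constant $\theta$ is chosen in terms of (a)–(c) only. The threshold for thinness is chosen next.

### 3.2 Frequency classes

Put $\rho=\max(r,1/\lambda)$. A *class* consists of a small length $\ell$, numbers $\mu\ge1$ and $w$, and polynomial vector fields $W$ and $\mathbf n$. It is of one of the following kinds.

- *Curve class.* The strip is thin, $\ell^2\gtrapprox\rho$, $\mu=1$, $W=\ell^2\gamma''$, $w=\ell^2$ and $\mathbf n=b$.
- *Surface class.* Here $\ell^2\le r=\rho$, $W=R$, $w=r$ and $\mathbf n=n$. Either $\mu=1$ and $\ell^2/r$ is small, or $\mu=\lambda\Delta\ell$ is large. In the latter case the class is called *supercritical*.

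For a class, define
$$Y_1=\lambda\mathbf n,\qquad Y_2=\frac\mu w\,\mathbf n\wedge\gamma',\qquad Y_3=\frac\mu{\ell w}\,\mathbf n\wedge W,\qquad\Theta(s)=\operatorname{hull}(Y_1,Y_2,Y_3),$$
$$V=\frac{\lambda\mu^2}{\ell w}\approx|\Theta(s)|,\qquad a=\frac\ell\mu,\qquad k=\frac\lambda w=\frac{a^2V}\ell .$$

**Lemma 3.2.** *There are $O(1)$ classes such that, for each good child, $A_{I'}P$ is a sum of one operator $T=\sum_JT_J$ for each class. Here the $J$ are intervals of radius $\ell$, and the following hold.*

*(i) $\mu\lessapprox\lambda\ell^2$. Up to $K^C$, the body $\Theta(s)$ equals $\{|\xi|\le\lambda,\ \|\xi\|_J\le\mu\}$ for $s\in J$.*

*(ii) The multiplier of $T_J$ is $\lessapprox a$ and has $\xi$-support in $K^C\Theta(s_J)$. These supports overlap $\lessapprox1$ times. If $\mu=1$, the time frequency is within $K^C$ of $-\xi\cdot\gamma(s_J)$. In the supercritical case it is within $K^C$ of $-p_\xi(u)$, where $u$ is a critical point of $p_\xi$ with $|v|\le2\theta$.*

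*(iii) For each $t$, the kernel of $T$, and of any partial sum, is $\lessapprox k$ and has $L^1$ norm $\lessapprox1$. It is supported in $\bigcup_{s,v}(t\Gamma(s,v)+K^C\Theta(s)^\circ)$.*

**Proof.** Put
$$c(\ell)=\sum_{i\ge2,\ j\ge0}\ell^{i-2}\sup_s|n\cdot\partial_s^i\partial_v^j\Gamma(s,0)|,\qquad\mathfrak d(\ell)=\Delta\ell+\ell^2c(\ell).$$
We include the polynomials $n\cdot\partial_s^i\partial_v^j\Gamma(s,0)$ and $b\cdot\partial_s^i\partial_v^j\Gamma(s,0)$ in the definition of good points.

Let $\ell_0\lessapprox\ell\lessapprox r^{1/2}$. The nonconstant coefficients of a patch of radius $\ell$ lie in $K^C\operatorname{hull}(\ell\gamma',R,\mathfrak d(\ell)n)$. For the normal components this follows from Lemma 3.1(b) and the definition of $c$. The tangential components are found by pairing with $n\wedge\gamma'/r$ and $n\wedge R/(\ell r)$, both of length $\lessapprox1/(\ell r^{1/2})$. The pure $v$-coefficients are covered by Lemma 3.1(b). The others, except $\ell\gamma'$ itself, have length $\lessapprox\ell r^{1/2}$.

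The normalization now gives $\mathfrak d(\ell)\gtrapprox\ell^C$. If $\ell$ is small, then $\nu\cdot n(s_J)\approx r$ on the support of the cutoffs, because $\theta$ is small. Therefore
$$\|\xi\|_J\lessapprox|\nabla_{z,v}p_\xi|+\mathfrak d(\ell)|\xi|\tag{3.3}$$
on that support.

*Case 1: $\lambda\mathfrak d(r^{1/2})\lessapprox1$.* Then the strip is thin. Continue the tree below $I'$ down to radius $\approx\rho^{1/2}$. Write $A_{I'}$ as the telescoping sum of $A_{I'}\Pi_{I'}$, the terms $A_J(\Pi_J-\Pi_{\hat J})$ with $\hat J$ the parent of $J$, and the bottom terms $A_J(1-\Pi_J)$. The first term is negligible because $\lambda$ is large.

Each other term is supported where $\|\xi\|_J\lessapprox1\lessapprox N_J(\xi)$. For the bottom terms this follows from (3.3) if $\rho=r$. If $\rho=1/\lambda$, it follows from $N_J\lessapprox\lambda\rho$ and Lemma 2.4(a). Lemma 2.4(b) gives the overlap.

Suppose that a term of radius $\ell$ is not negligible. Then $\lambda\lessapprox\ell^{-C}$, so $\ell$ is small. By Lemma 3.1(a), the coefficients of its patch lie in $K^C\operatorname{hull}(\ell\gamma',B(0,\ell^2))$. A frequency in its support satisfies $|\xi\cdot\gamma'|\lessapprox\ell^{-1}$ and $|\xi\cdot\gamma''|\lessapprox\ell^{-2}$. Hence $\xi=c_1b+\xi_1$, with $|\xi_1|\lessapprox\ell^{-2}$ and $\|\xi_1\|_J\lessapprox1$.

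Either $\lambda\lessapprox\ell^{-2}$ or $|c_1|\approx\lambda$, and in both cases $\|\lambda b\|_J\lessapprox1$. This inequality then holds at all good points, and (i) follows. The kernel of $T_J$ is $\lessapprox\ell V=k$ and is supported within $K^C\ell$ of $t\gamma(s_J)$. This gives (iii).

*Case 2: $\lambda\mathfrak d(r^{1/2})$ is large.* Since $\mathfrak d(r^{1/2})\lessapprox r$, we have $\rho=r$. Let $\ell\le r^{1/2}$ be maximal with
$$\ell^2c(\ell)\le\max(1/\lambda,\Delta\ell),$$
and put $\mu=\max(1,\lambda\Delta\ell)$. Then $\ell\gtrapprox\ell_0$ and $\ell^C\lessapprox\mathfrak d(\ell)\lesssim\mu/\lambda$, so $\ell$ is small. Either $\mu=\lambda\ell^2c(\ell)$ or $\ell=r^{1/2}\gtrapprox\Delta$, so $\mu\lessapprox\lambda\ell^2$.

Split $A_{I'}P$ smoothly into terms $T_J=A_JP$. Part (i) and the $\xi$-support follow from the first part of the proof and (3.3). Part (iii) holds because $|\nu|\approx r$, so that a ball of radius $1/\lambda$ carries parameter measure $\lessapprox\lambda^{-2}/r$.

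If $\mu$ is large, the patch over $J$ has curvature $\approx1$ after $\mu\Theta^\circ$ is mapped to the unit ball, and the frequency becomes $\approx\mu$. Stationary phase gives (ii). The overlap is bounded because $p_\xi$ has $O(1)$ nondegenerate critical points.

If $\mu\lessapprox1$, replace it by $1$. Then $\ell/r^{1/2}$ is small, by the assumption of Case 2, and $\lambda\ell^2c(\ell)\approx1$. The vectors $Y_2,Y_3$ have length $\lessapprox\lambda\ell/r^{1/2}$. They contribute $\lessapprox\ell/r^{1/2}$ to the coefficients $c_{ij}$ with $i\ge2$. So $N_J(\xi)\gtrapprox1$ on the support, and Lemma 2.4(b) gives the overlap. $\square$

By (i), $\Theta(s)$ changes by at most $K^C$ over distances $\ell$. Markov's inequality gives
$$\ell Y_i'(s)\in K^C\Theta(s).\tag{3.4}$$
Also, each patch of radius $\ell$ is covered by $\lessapprox\mu^2$ translates of $\Theta(s)^\circ$.

Call a class *osculating* if $\sup|\mathbf n\cdot\gamma''|$ is small. Then the strip is thin, $\mathbf n$ is nearly parallel to $b$, and $|\mathbf n\cdot\gamma|\approx\tau_0$. Otherwise call it *curved*. Then $|\mathbf n\cdot\gamma''|\approx1$ generically, and $\lambda\ell^2\approx\mu$.

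Write $\tilde\gamma=(\gamma,1)$, $\tilde Y_i=(Y_i,-Y_i\cdot\gamma)$ and $Z=\tilde Y_1$. Define
$$\tilde\Theta(s)=\operatorname{hull}(\tilde Y_1,\tilde Y_2,\tilde Y_3,\mu e_4),\qquad Q=\operatorname{hull}\bigcup_s\tilde\Theta(s),\qquad\tau=\mu+\sup_{s,i}|Y_i\cdot\gamma|.$$
The time frequency of $T$ is $\lessapprox\tau\lessapprox\lambda\tau_0$.

**Lemma 3.3.** $|Q|\gtrapprox\lambda^3\mu/w$.

**Proof.** For an osculating class, $Z/\lambda$ spans $\mathbb R^4$ after the shear. So $|Q|\gtrapprox\lambda^4$, which suffices because $\mu\lessapprox\lambda w$.

For a curved class use the identities $Z'\cdot\tilde\gamma=0$ and $Z''\cdot\tilde\gamma=-Z'\cdot\tilde\gamma'=\lambda\,\mathbf n\cdot\gamma''$. They show that $\zeta\mapsto(\zeta\cdot\tilde\gamma,\zeta\cdot\tilde\gamma')$ maps $Q$ onto a set of area $\gtrapprox\lambda^2$. It maps $\tilde\Theta(s)\subset Q$ onto a set of area $\lessapprox\mu^2/\ell$. Comparing central slices gives $|Q|\gtrapprox\lambda^2\ell\mu^{-2}\cdot\mu V$. $\square$

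### 3.3 The bilinear estimate

If $D$ is large enough, $\mathcal Nf$ is bounded by a sum over the classes of the $D'$-th largest of the $|T_{I'}f|$. Here $I'$ runs over the good children and $D'$ is a large constant. The same holds for $\mathcal N^*g$. So we may treat one class at a time.

**Lemma 3.4.** *Let $\mathcal J(s_1,\dots,s_j)$ be a vector polynomial of bounded degree with $\sup|\mathcal J|\approx1$. The $D'$-th largest of the $|T_{I'}f|$ is $\lessapprox\max\prod_i|T_{I_i}f|^{1/j}$. The maximum is over tuples of intervals $I_i$ of length $K^{-C}$ on whose product $|\mathcal J|\gtrapprox1$, and $T_{I_i}$ is the corresponding partial sum. The same holds for adjoints.*

**Proof.** Each of the $D'$ largest children contains a short interval with a comparable contribution. Among these, choose $1/K$-separated ones, more in number than the degree of $\mathcal J$. By Lagrange interpolation, $|\mathcal J|\gtrapprox1$ at some point of the grid formed by their centers. The bound persists on the product of the intervals if they are short enough. $\square$

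**Lemma 3.5.** *For a suitable $\mathcal J$ and all pairs in Lemma 3.4,*
$$\|T_{I_1}f\cdot T_{I_2}f\|_{L^2(\mathbb R^4)}^{1/2}\lessapprox k^{1/2}|Q|^{-1/4}\|\chi_\Omega\hat f\|_2 .$$

**Proof.** Shear so that $o=0$. Let $S_i\subset\mathbb R^4$ be the support of the multiplier of $T_{I_i}$. Since $\|T_{I_i}f\|_2\lessapprox a\|\chi_\Omega\hat f\|_2$, it suffices to show that
$$\chi_{S_1}*\chi_{S_2}\lessapprox(V/\ell)^2/|Q|.$$
We dominate $\chi_{S_i}$ by $K^CV/\ell$ times the push-forward of Lebesgue measure under a polynomial map $\Psi$. By the area formula, it is then enough to show that at each point some $4\times4$ minor of $(D\Psi,D\Psi)$ is $\gtrapprox|Q|$.

For $\mu=1$ take
$$\Psi(s,c)=c_1\tilde Y_1+c_2\tilde Y_2+c_3\tilde Y_3+c_4e_4,\qquad|c|\lessapprox1.$$
Consider first a curve class with $\lambda\ell^2\lessapprox1$. Then $\tilde Y_1,\tilde Y_2$ have length $\approx\lambda$ and span the annihilator of $\tilde\gamma,\tilde\gamma'$. Generic tangent lines of a curve with torsion are skew. So we may take $\mathcal J=\lambda^{-4}\det(\tilde Y_1(s_1),\tilde Y_2(s_1),\tilde Y_1(s_2),\tilde Y_2(s_2))$.

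For the other classes with $\mu=1$, the vectors $\tilde Y_2,\tilde Y_3,e_4$ have length at most $\theta'\lambda$, with $\theta'$ small. Let $U_j$ be these vectors divided by $\theta'$. On the support we have $\Psi=c_1(Z+\sum c_j'U_j)$, with $|c_1|\approx1$ and $c_j'$ small.

For a supercritical class take
$$\Psi=c_1Z(s,v)+c_4e_4,\qquad Z(s,v)=\frac\lambda r(\nu,-\nu\cdot\Gamma),\qquad|v|\le2\theta,\quad|c_1|\approx1,$$
and put $U_1=Z_v(s,0)$. The cross product observation in Lemma 3.1 gives $Z(s,v)\in K^C\tilde\Theta(s)$ for $|v|\le1$. So the Jacobian of $\Psi$ is $\lessapprox V/\ell$.

Conversely, at $v=0$ the spatial parts of $Z,\ell Z_s,Z_v$ have determinant $\approx\lambda^3\ell\Delta^2/r=V$. These three vectors annihilate $\tilde\gamma$. Since $|n\cdot\Gamma_{vv}|\lessapprox\Delta\ell$, one of $\ell^2Z_{ss}$ and $\ell Z_{sv}$ has pairing $\gtrapprox\mu$ with $\tilde\gamma$. So these vectors generate $\tilde\Theta(s)$, up to $K^C$.

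In the last two cases let $Q^+$ be the hull of all $Z(s)$ and $U_j(s)$. Then $Q\subset K^CQ^+$ and $Q^+\subset B(0,K^C\lambda)$, with constants independent of $\theta$ and $\theta'$. Map $Q^+$ to the unit ball. By Lemma 3.1(c),(d), we still have $\sup|Z\wedge Z'|\gtrapprox1$.

We claim that the spaces $L(s)=\operatorname{span}(Z,Z',U_j)$ at two generic points span $\mathbb R^4$. Suppose that $\dim L\ge3$ generically. Then either $L$ is constant, hence equal to $\mathbb R^4$, or two generic values differ and span $\mathbb R^4$. If $\dim L=2$, then $Z$ alone spans $\mathbb R^4$. It defines a nonplanar projective curve, whose generic tangent lines are skew.

Passing to the limit, the vector $\mathcal J$ of minors of $(Z,Z',U_j)$ at $s_1$ and $s_2$ has supremum $\gtrapprox1$. The minors of $(D\Psi,D\Psi)$ are small perturbations of these, up to factors $\approx1$. $\square$

### 3.4 The case $\alpha+\beta\le1$

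By Lemmas 3.2 and 3.5, each class has the bounds
$$1\ \text{ at }(0,0),\qquad k\ \text{ at }(1,0),\qquad a\tau^{1/2}\ \text{ at }(\tfrac12,\tfrac12),\qquad k^{1/2}(\tau/|Q|)^{1/4}\ \text{ at }(\tfrac12,\tfrac14).\tag{3.5}$$

**The triangle $\Delta^1$.** The geometric mean of these bounds is $k^\alpha(\tau/|Q|)^\beta$. Apply Lemma 2.3(iii) with $\mathcal E=\frac12Q^\circ$ and $\mathcal U$ the good parameters. We may take
$$\Sigma=\bigcup_{(s,v)\in\mathcal U}\big(-\tfrac32\Gamma(s,v)+K^C\Theta(s)^\circ\big).$$
This set has volume $\lessapprox\mu^2/(\ell V)=1/k$. Hence $\mathfrak B\gtrapprox k^\alpha(\tau/|Q|)^\beta$.

**The triangle $\Delta^2$.** Apply Lemma 2.3(i) to a generic patch of radius $\ell$, with $E=K^C\mu\Theta(s)^\circ$. This gives
$$\mathfrak B\gtrapprox\mathfrak b(\alpha,\beta):=\ell(\mu^3/V)^{\beta-\alpha}(\tau/\mu)^\beta.$$
Lemma 3.3 and $\mu\lessapprox\lambda\ell^2$ imply $|Q|\gtrapprox\mu V/\ell^2$. So at each of the three vertices the bound (3.5) is $\lessapprox\mu^{2\alpha-\beta-1}\mathfrak b(\alpha,\beta)$. The exponent of $\mu$ is non-positive on $\Delta_0$.

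**The triangle $\Delta^3$.** Here we add up the classes. Let $\kappa$ be the minimum of $\mu/(\lambda\ell^2)$ over the osculating classes, or $1$ if there are none. By (3.5) and Lemma 3.3, $\mathcal N$ has the bounds
$$(\tau_0/\rho)^{1/4}\ \text{ at }(\tfrac12,\tfrac14),\qquad(\tau_0/\kappa)^{1/2}\ \text{ at }(\tfrac12,\tfrac12).\tag{3.6}$$
If the strip is not thin, then $\rho\approx\kappa\approx1$ and (3.1) suffices. For thin strips we need the following lemma, proved in Subsection 3.6.

**Lemma 3.6.** *If the strip is thin, $\mathcal N$ has the bound $\delta^{-\epsilon}\tau_0^\beta$ at $(\frac38,\frac14)$ and at $(\frac13,\frac13)$.*

On the triangle $[(0,0),(\frac13,\frac13),(\frac38,\frac14)]$ we now use (3.1).

On $[(0,0),(\frac38,\frac14),(\frac12,\frac14)]$ use Lemma 2.3(iii), with $\mathcal E$ a sheared ball of radius $\rho$. The $\rho$-neighborhood of the good part of the strip has volume $\lessapprox\rho^2$. So $\mathfrak B\gtrapprox\tau_0^\beta\rho^{3\beta-2\alpha}$, and this dominates the bounds at all three vertices.

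The quadrilateral $[(\frac13,\frac13),(\frac38,\frac14),(\frac12,\frac14),(\frac12,\frac12)]$ remains. Put $\sigma=\min(\kappa,\rho^{1/3})$. A generic patch of radius $\sigma$ has diameter $\lessapprox\rho^{1/3}$. We claim that it lies in a slab of thickness $\lessapprox\sigma^3$ whose central plane has distance $\gtrapprox\tau_0$ from the origin.

If $\sigma=\rho^{1/3}$, use the normal $b$. Indeed $\Gamma(s,v)-\gamma(s)=c\gamma'(s)+O(K^Cr)$ with $|c|\lessapprox r^{1/2}$.

If $\sigma=\kappa$, use the normal $\mathbf n$ of the class attaining $\kappa$. The patch of radius $\ell$ has thickness $\lessapprox\mu/\lambda=\kappa\ell^2$ in this direction. Since $|\mathbf n\cdot\gamma'''|\approx1$, we get $\ell\lessapprox\kappa$. The patch of radius $\sigma$ therefore has thickness $\lessapprox\kappa\sigma^2+\sigma^3$. This proves the claim.

Lemma 2.3(i) now gives
$$\mathfrak B\gtrapprox\tau_0^\beta\,\sigma^{1-3\alpha}\rho^{-\frac23(\alpha-\beta)}.$$
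This dominates Lemma 3.6 and (3.6) at all four vertices. Part (a) is proved.

### 3.5 The case $\alpha+\beta>1$

Fix a class and let $Q_0$ be the hull of all $\Theta(s)$. Change coordinates linearly so that $Q_0$ is the unit ball. Put $\sigma^2=V/\ell$, so that $k=a^2\sigma^2$. We always have
$$\|T^*g\|_2^2\lessapprox a^2\tau\omega G,\qquad|T^*g|\lessapprox\min(\tau,kG).$$
We first treat small $\sigma$.

**Step 1: the frequencies lie near a curved cone.** Put $Y=Y_1$ and $Y^*=Y\wedge Y'$. Before the change of coordinates we had $Q_0\subset B(0,K^C\lambda)$. So now $|Y^*|\approx1$ generically, and $|\xi|\approx1$ on the support.

By (3.4), $|\det(Y_i,Y_i',Y_j)|\lessapprox\sigma^2$ for all $i,j$. Hence
$$Y_i=c_1Y+c_2Y'+O(K^C\sigma^2).$$
The $Y_i$ span $\mathbb R^3$, so $Y$ is not planar in the limit. Thus $|\det(Y,Y',Y'')|\approx1$ generically. Next,
$$\det(Y_i,Y_i',Y)=c_2^2\det(Y',Y'',Y)+O(K^C\sigma^2),$$
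which gives $|c_2|\lessapprox\sigma$. Consequently, for $s'$ within $\sigma$ of a generic $s$,
$$\Theta(s')\subset K^C\operatorname{hull}(Y,\sigma Y',\sigma^2Y^*)(s).\tag{3.7}$$
The frequencies therefore lie within $K^C\sigma^2$ of the curved cone generated by $Y$.

Apply Lemma 3.4 with $\mathcal J=\det(Y^*(s_1),Y^*(s_2),Y^*(s_3))\prod_i\det(Y,Y',Y'')(s_i)$. Then apply Lemma 6.1 in $\mathbb R^3$, between the scales $1$ and $\sigma^{-2}$. Since $p'\le3$, on each ball $B$ of radius $\sigma^{-2}$ we obtain
$$\frac1{|B|}\int_B|\mathcal N^*g|^{p'}\lessapprox\delta^{-\epsilon}\max_{I_i}\Big(\frac1{|B|}\int_{K^CB}|T_{I_i}^*g|^2\Big)^{p'/2}.\tag{3.8}$$

**Step 2: the local averages.** Let
$$\Sigma=\bigcup_{t,s,v}\big(t\Gamma(s,v)+K^C\Theta(s)^\circ\big),$$
with $s$ good, and put $L=\sigma^{-2}$. Each translate of $\Theta(s)^\circ$ sweeps out volume $\lessapprox\tau/V$. So $|\Sigma+B(0,1)|\lessapprox\tau/k$. We claim that
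$$|\Sigma+B(0,L)|\lessapprox L\tau/k.\tag{3.9}$$

The set $\Sigma$ is semialgebraic of bounded complexity. The entropy bound by Vitushkin variations [YC, Theorem 3.5] therefore gives
$$|\Sigma+B(0,L)|\lesssim L|\Sigma+B(0,1)|+L^2\operatorname{diam}\Sigma+L^3.$$
By (3.7), $K^C\Theta(s)^\circ$ contains $LY^*(s)$. Hence $L\lessapprox\operatorname{diam}\Sigma\lessapprox\sup|\Gamma|$.

Moreover, $\Sigma$ contains the surfaces $(t,z)\mapsto t\Gamma+zLY^*$ and $(s,z)\mapsto\Gamma+zLY^*$. Their areas are $\gtrapprox L|\Gamma\wedge Y^*|$ and $\gtrapprox L|\Gamma_s\wedge Y^*|$. Since $|Y^*\wedge(Y^*)'|\approx1$, differentiating $\Gamma\wedge Y^*$ in $s$ shows that one of these is $\gtrapprox L\sup|\Gamma|$ for generic parameters. Thus $L\operatorname{diam}\Sigma\lessapprox|\Sigma+B(0,1)|$, and (3.9) follows.

On $K^CB$, the function $T_{I_i}^*g$ depends only on the part of $g$ over a set of measure $\lessapprox L\tau/k$. By the $L^2$ bound,
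$$\frac1{|B|}\int_{K^CB}|T_{I_i}^*g|^2\lessapprox L^{-3}\cdot a^2\tau\cdot\frac{L\tau}k=(\sigma\tau)^2 .$$
Summing (3.8) over $B$ gives (3.2) for $\mathcal N^*g$, with $\mathfrak m=\sigma\tau$ and a loss $\delta^{-\epsilon}$.

**Step 3: the test.** Let $E$ be the polar of the hull in (3.7). Then $k|E|\approx a^2/\sigma$. The patch of radius $\sigma$ is covered by $\lessapprox\sigma\mu^2/\ell$ translates of bodies $\Theta(s')^\circ$, hence by $\lessapprox\sigma/(k|E|)$ translates of $E$. We claim that for a generic center,
$$\mathcal D\gtrapprox\sigma\tau/k\tag{3.10}$$
in Lemma 2.3(ii). That lemma then gives
$$\mathfrak B\gtrapprox k|E|^{1-\alpha}(\sigma\tau/k)^\beta\approx(a^2\tau)^{1-\alpha}(\sigma\tau)^{\alpha+\beta-1}k^{\alpha-\beta},$$
which is the constant in (3.2).

If $\sigma$ is not small, then $k\gtrapprox a^2$. We use (3.2) with $\mathfrak m=\tau$, and run the same test with $E=Q_0^\circ$ and a patch of radius $1/K$.

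It remains to prove (3.10). It is invariant under linear maps, so we return to the normalized coordinates. For a supercritical class, the vectors $Z(s,v)$ generate $Q$. Their last coordinate gives $\sup|\det(\Gamma,\Gamma_s,\Gamma_v)|\gtrapprox r\tau/\lambda=\tau/k$, as required.

Let $\mu=1$. The body $K^CE$ contains $\mathbf n/\lambda$. For a surface class, $W=\Gamma_v$. For a curve class, $Q_0$ is comparable to $B(0,\lambda)$ and $\sigma\approx1/(\lambda\ell^2)$, so $K^CE$ contains $W$ modulo $\gamma'$. The determinants of $\sigma\gamma'$ with two of $\gamma,W,\mathbf n/\lambda$ therefore give
$$\mathcal D\gtrapprox\frac\sigma k\big(1+|Y_1\cdot\gamma|+|Y_2\cdot\gamma|\big).$$

For an osculating class, $|Y_1\cdot\gamma|\approx\lambda\tau_0\gtrapprox\tau$. For a curved class, write $\ell Y_1'=\sum c_iY_i$. Here $|c_i|\lessapprox1$ by (3.4), and pairing with $\ell\gamma'$ gives $|c_3|\approx1$. Also $Y_1'\cdot\gamma=(Y_1\cdot\gamma)'$. Hence $\sup|Y_3\cdot\gamma|\lessapprox\sup|Y_1\cdot\gamma|+\sup|Y_2\cdot\gamma|$. This proves (3.10), and with it part (b). $\square$

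### 3.6 Proof of Lemma 3.6

Projecting $f$ to $\Omega$, we may assume that $|f|\lessapprox1$ and $\|f\|_2^2\lessapprox\omega G$. Freeze $v$ and apply the telescoping of Case 1 in Lemma 3.2 to the curve $\Gamma(\cdot,v)$. It gives $O(1)$ curve classes with $\lambda^{-1/2}\lessapprox\ell\lessapprox\lambda^{-1/3}$.

Fix $\ell$. Use Lemma 3.4 to select three intervals on which the vectors $\tilde\gamma$ are transversal and the tangent lines are pairwise skew. Since the strip is thin, these properties persist for the curves $\Gamma(\cdot,v_i)$.

By Minkowski's inequality in $v_1,v_2,v_3$ and Bernstein's inequality in $t$, it suffices to prove
$$\int\prod_{i=1}^3|F_i|^{4/3}\lessapprox\delta^{-\epsilon}\lambda^{-1}\|f\|_2^3,\qquad\int\prod_{i=1}^3|F_i|\lessapprox\delta^{-\epsilon}\lambda^{-1}\|f\|_2^2.\tag{3.11}$$
Here $F_i=\sum T_Jf$ is the part over $I_i$ for the $i$-th curve. We write $\gamma$ for any of the three curves and shear so that $o=0$. The frequencies of $F_i$ satisfy
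$$|\zeta|\approx\lambda,\qquad|\zeta\cdot\tilde\gamma^{(j)}(s)|\lessapprox\ell^{-j}\quad(j=0,1,2)$$
for some $s\in I_i$. Put $\kappa=1/(\lambda\ell^2)$ and $\rho_0=1/(\lambda\kappa^2)$, so that $\rho_0\lessapprox\kappa\lessapprox1$. Let $E_\varrho F(z)$ be the average of $|F|^2$ over $B(z,K^C\varrho)$.

*Scales below $\rho_0$.* Moving $s$ by $\lessapprox\kappa$ to a zero of $\zeta\cdot\tilde\gamma''$ shows that $\zeta$ is within $K^C/\rho_0$ of the two-dimensional cone generated by $(b,-b\cdot\gamma)$. These three cones are pairwise transversal. Plancherel's theorem then shows that the average of $|F_iF_j|^2$ over a ball of radius $\rho_0$ is $\lessapprox E_{\rho_0}F_i\,E_{\rho_0}F_j$. If $\kappa\approx1$, this holds by local constancy. By Hölder's inequality, we may replace $|F_i|$ by $(E_{\rho_0}F_i)^{1/2}$ in (3.11).

*Scales above $\rho_0$.* We check the hypothesis of Lemma 6.1. Let $\varrho\le\ell$, and consider a frequency ball with center $\zeta_0$ and radius $1/\varrho$. The relevant $s$ satisfy $|\zeta_0\cdot\tilde\gamma'(s)|\lessapprox1/\varrho$. They form $O(1)$ intervals of length $\lessapprox(\lambda\varrho)^{-1/2}$. If $s_0$ lies in the same interval as $s$, then
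$$|\zeta\cdot\tilde\gamma(s_0)|\lessapprox1+\varrho^{-1}(\lambda\varrho)^{-1/2}.$$
If $\varrho\ge\ell$, the ball meets the supports of $\lessapprox1$ terms $T_J$, by Lemma 2.4(b). Each of these lies in a slab of thickness $\lessapprox1$. So Lemma 6.1 applies between $\rho_0$ and any larger scale up to $1$.

*Sectors.* Group the $J$ into intervals of length $\kappa$, with centers $s_\iota$ and partial sums $F^\iota$. Then $|F^\iota|\lessapprox\kappa$. The frequency directions of $F^\iota$ are within $K^C\kappa$ of $\pm b(s_\iota)$. So the $F^\iota$ are almost orthogonal on balls of radius at least $\rho_0$, and $E_{\rho_0}F_i\lessapprox\kappa$.

The $L^2$ bound of the class is $\ell$, and its kernel has bounded support. Applying Lemma 6.1 up to scale $1$ gives
$$\int\prod(E_{\rho_0}F_i)^{2/3}\lessapprox\kappa^{1/2}\int\prod(E_{\rho_0}F_i)^{1/2}\lessapprox\delta^{-\epsilon}\kappa^{1/2}\rho_0^{-1/2}\ell^3\|f\|_2^3 .$$
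Since $\kappa^{1/2}\rho_0^{-1/2}\ell^3=\lambda^{-1}$, this is the first inequality in (3.11).

For the second, apply Lemma 6.1 only up to scale $\kappa$. As $(\kappa/\rho_0)^{1/2}\ell^3=\lambda^{-1}$, it remains to show that
$$\int(E_\kappa F_i)^{3/2}\lessapprox\ell^3\|f\|_2^2.\tag{3.12}$$
The kernel of the $\iota$-th partial sum is supported within $K^C\kappa$ of $t\gamma(s_\iota)$. By local orthogonality, for $t$ in a fixed bounded interval,
$$E_\kappa F_i(y,t)\lessapprox\ell^2\,\mathcal W(y,t),\qquad\mathcal W(y,t)=\sum_\iota W_\iota(y-t\gamma(s_\iota)).$$
Here $W_\iota(y)$ is $\kappa^{-3}$ times the squared $L^2$ norm of the part of $f\chi_{B(y,K^C\kappa)}$ with frequency in the $\iota$-th sector. The sum $W_*=\sum W_\iota$ satisfies $W_*\lessapprox1$ and $\int W_*\lessapprox\|f\|_2^2$. So (3.12) follows from the Cauchy–Schwarz inequality once we know that $\|\mathcal W\|_2\lessapprox\|W_*\|_2$.

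For fixed $\xi$, Plancherel's theorem in $t$ gives Gallagher's inequality
$$\int_{|t|\lesssim1}\Big|\sum_\iota\widehat{W_\iota}(\xi)e^{-it\xi\cdot\gamma(s_\iota)}\Big|^2dt\lesssim\int\Big|\sum_{|\xi\cdot\gamma(s_\iota)-c|\le c_0}\widehat{W_\iota}(\xi)\Big|^2dc$$
with a small constant $c_0$. Each index set on the right consists of $O(1)$ intervals, hence of $O(\log\lambda)$ dyadic blocks. A given block occurs only for $c$ in a set of bounded measure. Therefore
$$\|\mathcal W\|_2^2\lessapprox\sum_{\text{blocks}}\Big\|\sum_{\iota\in\text{block}}W_\iota\Big\|_2^2\lessapprox\|W_*\|_2^2,$$
where the last step uses $W_\iota\ge0$. $\square$

## 4 Proof of Theorem 1.1

We use two known results.

- Dillen [Di], see also [dB]: a real polynomial in two variables with nonzero constant Hessian determinant is either quadratic or, after a linear change of variables and modulo affine terms, of the form $cz_1z_2+g(z_1)$.
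- The Yomdin–Gromov lemma [Gr]: for every $N$, a semialgebraic subset of the unit cube of dimension at most one is covered by $O(1)$ arcs in it of $C^N$ norm at most $1$. The number of arcs depends only on $N$ and the complexity.

**Proposition 4.1.** *Let $\Phi$ be a polynomial of bounded degree with bounded coefficients, and let $\mathcal O$ be a disc of radius $\delta^\epsilon$. The set $\{x\in\mathcal O:|H\Phi(x)|\ge\delta^{N_1}\}$ is covered by $O(\delta^{-2\epsilon})$ sets $X([-\frac14,\frac14]^2)$. Each $X$ satisfies (S1) and (S2), with constants independent of $\delta$, and has image in a fixed dilate of $\mathcal O$.*

**Proof.** *Step 1: maximal boxes meet a few curves.* Call $M$ admissible at $x$ if $\|M\|\le\delta^\epsilon$ and the coefficient vector of $\Phi_{x,M}$ has norm at most $10$. Suitable multiples of $|D^2\Phi(x)|^{-1/2}$ are admissible and have determinant at least $\delta^{CN_1}$. Choose an admissible $M$ with $|\det M|$ maximal.

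There is $c>0$ such that either $\|M\|\ge c\delta^\epsilon$, or $H\Phi_{x,M}$ oscillates by at least $c$ on the unit disc $\mathbb D$. Otherwise a sequence of the $\Phi_{x,M}$, with $\|M\|\delta^{-\epsilon}\to0$, converges to a polynomial $\Psi$ with $H\Psi\equiv\pm1$. By Dillen's theorem there is $M_1$ with $|\det M_1|=2$ such that $\frac12\Psi\circ M_1$ has norm less than $10$. In the non-quadratic case, contract $z_1$ and expand $z_2$. Then $MM_1$ is eventually admissible, contradicting maximality.

Fix a small $c_1>0$. By this dichotomy, $x+c_1M\mathbb D$ meets one of $O(\log\frac1\delta)$ fixed algebraic curves. These are level curves of $|H\Phi|$ at values in geometric progression, together with the lines of a grid. So $x\in x^*+c_1M\mathbb D$, where $x^*$ lies on one of the curves and $M$ is admissible at $x^*$ up to constants.

*Step 2: polynomial families of boxes.* Up to a bounded factor with bounded inverse, $M$ has columns $\rho_1e_1,\rho_2e_2$, with $\rho_1\ge\rho_2$ dyadic. Here $e_1,e_2$ are unit null vectors of $D^2\Phi(x^*)$ if $H\Phi<0$, and semialgebraically chosen unit eigenvectors if $H\Phi>0$.

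Fix $\rho_1,\rho_2$ and the dyadic sizes of $\det M$ and $H\Phi$. There are only $(\log\frac1\delta)^C$ choices. The resulting pairs $(x^*,M)$ lie on $O(1)$ arcs $(x(s),M(s))$ of bounded $C^N$ norm, along which $M(s)$ is admissible up to constants.

These arcs have the following property, for a small constant $c_2$.

> $(*)$ As long as $x(s')$ remains in $x(s)+c_2M(s)\mathbb D$, the matrix $M(s)^{-1}M(s')$ and its inverse remain bounded.

If $H\Phi>0$, both ellipses are determined by $D^2\Phi$ and their area, so $(*)$ is clear. If $H\Phi<0$, the null directions stay close to the axes in the coordinates given by $M(s)$. So $M(s)^{-1}M(s')$ has columns $a_1(1,O(c_2))$ and $a_2(O(c_2),1)$. We have $|a_1|\sim1$ because the longer column has length $\rho_1$ throughout, and $|a_1a_2|\sim1$ by the determinant.

Cut each arc into $\delta^{-\epsilon}$ pieces and replace each piece by its Taylor polynomial. If $N$ is large, the error is far below the smallest box. Admissibility, $(*)$ and the covering property all persist.

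*Step 3: strips.* Cut the parameter interval into $O(\log\frac1\delta)$ intervals. On each we arrange that either $|M^{-1}x'|\le1$, or $|M^{-1}x'|\sim1/\ell_0$ for a constant $\ell_0$ and a fixed column $e$ of $M$ satisfies $|\det(x',e)|\sim|\det M|/\ell_0$.

By $(*)$, the parts where $|M^{-1}x'|\le1$, and the parts within $O(\ell_0)$ of an endpoint, are covered by $O(1)$ admissible parallelograms. These are strips with $\ell_0=1$.

On the rest, $(*)$ and Markov's inequality give (S2). Multiplying $e$ and $\ell_0$ by a small constant gives (S1). The patch at $s$ still covers $x(s)+Cc_1M(s)\mathbb D$ if $c_1$ is small, and $c_1$ affects only the number of curves. Finally, a Whitney decomposition of each interval provides the room needed between $[-\frac14,\frac14]$ and $[-1,1]$. $\square$

**Proof of Theorem 1.1.** Let $(\alpha,\beta)\in\mathfrak T(U)\cap\Delta_0$. We first show that for every $\epsilon>0$,
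$$\|\mathcal M_{loc}(|f|*\varphi_\delta)\|_q\lesssim\delta^{-C\epsilon}\|f\|_p,\tag{4.1}$$
with $C$ absolute.

Locally, $S$ is the graph of a smooth function $\Phi_0$. Parts of $S$ of area $O(\delta^{10})$ contribute $O(1)$ to (4.1). By finite type and the one-dimensional sublevel set estimate, there is $m_0$, depending only on $S$, such that $\{|D^2\Phi_0|\le2\delta^{m_0}\}$ is such a part. Fix $N\gg m_0$.

On each disc $\mathcal O$ of radius $\delta^\epsilon$, let $\Phi$ be a Taylor polynomial of $\Phi_0$, accurate to $\delta^N$ in $C^2$, plus $\frac c2|x|^2$ with $c\in[\delta^N,2\delta^N]$. Averaging over $c$, we can arrange that $\{|H\Phi|<\delta^{2N+20}\}$ has area $O(\delta^{10})$. Replacing $\Phi_0$ by $\Phi$ is harmless at resolution $\delta$.

Apply Proposition 4.1. In its Step 3 we make $O(1)$ further cuts, so that on each interval either every segment $X(s,\cdot)$ or none contains a point with $|D^2\Phi|\ge\delta^{m_0}$. Discard the strips with no such point, and those with Jacobian below $\delta^{20}$.

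For a remaining strip, each patch considered in (S3) contains a point with $|D^2\Phi|\ge\delta^{m_0}$. Near that point the patch covers a disc of radius $\delta^{Cm_0}$ on which $|D^2\Phi|\gtrsim\delta^{m_0}$. So (S3) holds with $m$ depending only on $m_0$. We choose $N>m+4$.

Let $r_0$ be the size of the Jacobian of $X$. By Bézout's theorem, $X$ pushes $r_0\,ds\,dv$ forward to a bounded density. The strip lies within $C\delta^N$ of $U$, and this error is absorbed by $B_*$ in (2.1). So (T1) and (T2) give $r_0\mathfrak B\lesssim B$. Summing Theorem 2.2 over the strips and the discs proves (4.1).

By (4.1), the norm of $\mathcal M_{loc}$ on frequencies $|\xi|\sim\lambda$ is $O(\lambda^\epsilon)$ at every point of $\mathfrak T(U)\cap\Delta_0$. Oh [Oh, Theorem 1.3] proved that for surfaces of finite type and all sufficiently large $p_0$, the operator $f\mapsto\chi(t)A_tf$ maps $L^{p_0}(\mathbb R^3)$ to $L^{p_0}_{2/p_0-\epsilon}(\mathbb R^4)$. By Sobolev embedding, (1.1) holds at $(1/p_0,1/p_0)$.

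An interior point of $\mathfrak T(U)\cap\Delta_0$ either equals this point or lies strictly between it and a point of $\mathfrak T(U)\cap\Delta_0$. Interpolation gives (1.1). Summation over dyadic $\lambda$ completes the proof. $\square$

## 5 Proof of Theorem 1.2

If $\mathcal M_{loc}$ maps $L^p$ to $L^q$, then (T1) is a special case, and (T2) follows from Hölder's inequality.

Now suppose that (T1) and (T2) hold, and take a point of $U$ whose tangent plane misses the origin.

- For a ball of radius $\delta$, the maximal function is $\gtrsim\delta^2$ on a set of measure $\gtrsim1$. So (T1) gives $\alpha\le\frac23$.
- For a $\delta^{1/2}\times\delta^{1/2}\times\delta$ ellipsoid parallel to the tangent plane, it is $\gtrsim\delta$ on a set of measure $\gtrsim\delta$. So (T1) gives $\beta\ge2\alpha-1$.
- Apply (T2) with $E=B(0,\delta)$, $t\equiv1$, and $f$ the indicator function of the $\delta$-neighborhood of $-U$. This gives $\delta^3\lesssim\delta^{3(1-\beta)+\alpha}$, so $\alpha\le3\beta$.

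Together with $\beta\le\alpha$, these inequalities define $\Delta_0$. $\square$

## 6 Appendix

### 6.1 A trilinear estimate

We use the multilinear Kakeya theorem in the form of [CV, Theorem 1]. For three families of infinite unit tubes $T$ in $\mathbb R^n$, $n\ge3$, with directions $e(T)$ and weights $a_T\ge0$,
$$\int\Big(\sum_{T_1,T_2,T_3}|e(T_1)\wedge e(T_2)\wedge e(T_3)|\prod_ia_{T_i}\chi_{T_i}\Big)^{1/2}\lesssim\prod_i\Big(\sum_{T_i}a_{T_i}\Big)^{1/2}.$$
Recall that $E_\varrho F$ is the average of $|F|^2$ over balls of radius $K^C\varrho$.

**Lemma 6.1.** *Let $n\in\{3,4\}$ and $1\lessapprox\lambda\varrho_-\lessapprox\lambda\varrho_+\le\delta^{-C}$. Suppose that for each $\varrho\in[\varrho_-,\varrho_+]$, the part of $\operatorname{supp}\widehat{F_i}$ in any ball of radius $1/\varrho$ is covered by $\lessapprox1$ slabs of thickness*
$$\lessapprox\varrho_+^{-1}+\varrho^{-1}(\lambda\varrho)^{-1/2}.$$
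*Suppose also that the unit normals of these slabs satisfy $|e_1\wedge e_2\wedge e_3|\gtrapprox1$. Then for each ball $B$ of radius $\varrho_+$ and center $z$, and each $\epsilon>0$,*
$$\frac1{|B|}\int_B\prod_{i=1}^3(E_{\varrho_-}F_i)^{1/2}\lessapprox\delta^{-\epsilon}\Big(\frac{\varrho_+}{\varrho_-}\Big)^{\frac{n-3}2}\prod_{i=1}^3\big(E_{\varrho_+}F_i(z)\big)^{1/2}.$$

**Proof.** This is the induction of [BCT]. At the cost of $\delta^{-\epsilon}$, we may assume that $\lambda\varrho_-\ge\delta^{-\epsilon/10}$. Then $O_\epsilon(1)$ steps of the form
$$\varrho\mapsto\varrho'=\min(\varrho_+,\varrho(\lambda\varrho)^{1/2})$$
reach $\varrho_+$. So it suffices to treat one step.

Decompose $F_i$ smoothly into frequency cubes of side $1/\varrho'$. Group these into functions $F_{i,\iota}$, each with frequencies in one cube of side $\sim1/\varrho$ and in one slab of thickness $\lessapprox1/\varrho'$. Local orthogonality gives
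$$E_\varrho F_i\lessapprox\sum_\iota E_\varrho F_{i,\iota},\qquad\sum_\iota E_{\varrho'}F_{i,\iota}\lessapprox E_{\varrho'}F_i .$$
On a ball of radius $\varrho'$, the function $E_\varrho F_{i,\iota}$ is majorized by a weighted sum of $\varrho$-tubes normal to its slab. The total weight is $\lessapprox(\varrho'/\varrho)^{n-1}E_{\varrho'}F_{i,\iota}$. The Kakeya inequality now gives the factor
$$(\varrho/\varrho')^n(\varrho'/\varrho)^{3(n-1)/2}=(\varrho'/\varrho)^{(n-3)/2}.\qquad\square$$

### 6.2 Hölder continuity and the proof of Theorem 1.5

By (1.1), for $|z|\le1$ and some $c'>0$,
$$\Big\|\sup_{t\in[1,2]}|A_tf(\cdot+z)-A_tf|\Big\|_q\lesssim\sum_{\lambda\ \mathrm{dyadic}}\lambda^{-c}\min(1,\lambda|z|)\,\|f\|_p\lesssim|z|^{c'}\|f\|_p .$$
By [LWZ, Theorem 1.20 and Corollary 1.21], in the form used in [LW], this continuity property and the $L^p\to L^q$ bound for $\mathcal M_{loc}$ imply sparse domination of $\mathcal M$ and the weighted inequality of Theorem 1.5. $\square$

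## References

[BCT] J. Bennett, A. Carbery, T. Tao, On the multilinear restriction and Kakeya conjectures, *Acta Math.* 196 (2006).

[BDH] D. Beltran, J. Duncan, J. Hickman, Off-diagonal estimates for the helical maximal function, arXiv:2305.17133.

[BDIM] S. Buschenhenke, S. Dendrinos, I. A. Ikromov, D. Müller, Estimates for maximal functions associated to hypersurfaces in $\mathbb R^3$ with height $h<2$: Part I, arXiv:1704.06520.

[BG] J. Bourgain, L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, *Geom. Funct. Anal.* 21 (2011).

[BGHS] D. Beltran, S. Guo, J. Hickman, A. Seeger, Sharp $L^p$ bounds for the helical maximal function, arXiv:2102.08272.

[BIM] S. Buschenhenke, I. A. Ikromov, D. Müller, Estimates for maximal functions associated to hypersurfaces in $\mathbb R^3$ with height $h<2$: Part II, arXiv:2209.07352.

[BLMW] S. Buschenhenke, W. Li, D. Müller, H. Wang, $L^p$-estimates for maximal averages along mixed homogeneous hypersurfaces in $\mathbb R^3$, arXiv:2608.22012.

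[CV] A. Carbery, S. I. Valdimarsson, The endpoint multilinear Kakeya theorem via the Borsuk–Ulam theorem, *J. Funct. Anal.* 264 (2013).

[dB] M. de Bondt, Polynomials with constant Hessian determinants in dimension three, arXiv:1203.6605.

[Di] F. Dillen, Polynomials with constant Hessian determinant, *J. Pure Appl. Algebra* 71 (1991).

[DZ] S. Dendrinos, E. Zimmermann, On $L^p$-improving for averages associated to mixed homogeneous polynomial hypersurfaces in $\mathbb R^3$, arXiv:1702.03988.

[Gr] M. Gromov, Entropy, homology and semialgebraic geometry, *Astérisque* 145–146 (1987).

[IKM] I. A. Ikromov, M. Kempe, D. Müller, Estimates for maximal functions associated with hypersurfaces in $\mathbb R^3$ and related problems of harmonic analysis, *Acta Math.* 204 (2010).

[KLO] H. Ko, S. Lee, S. Oh, Maximal estimates for averages over space curves, *Invent. Math.* 228 (2022).

[Le] S. Lee, Endpoint estimates for the circular maximal function, *Proc. Amer. Math. Soc.* 131 (2003).

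[LV] S. Lee, A. Vargas, On the cone multiplier in $\mathbb R^3$, *J. Funct. Anal.* 263 (2012).

[LW] W. Li, H. Wang, Maximal functions related to homogeneous hypersurfaces in $\mathbb R^3$, arXiv:2406.06876.

[LW2] W. Li, H. Wang, $L^p(\mathbb R^3)$-estimates for maximal averages along mixed homogeneous hypersurfaces with vanishing Hessian, arXiv:2611.19399.

[LWZ] W. Li, H. Wang, Y. Zhai, $L^p$-improving bounds and weighted estimates for maximal functions associated with curvature, *J. Fourier Anal. Appl.* (2023).

[LY] J. Li, T. Yang, Decoupling for smooth surfaces in $\mathbb R^3$, arXiv:2110.08441.

[MSS] G. Mockenhaupt, A. Seeger, C. D. Sogge, Wave front sets, local smoothing and Bourgain's circular maximal theorem, *Ann. of Math.* 136 (1992).

[Oh] S. Oh, Maximal estimates for averages over degenerate hypersurfaces, arXiv:2501.00858.

[Sch] J. Schwend, Near optimal $L^p\to L^q$ estimates for Euclidean averages over prototypical hypersurfaces in $\mathbb R^3$, *Math. Ann.*

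[SS] W. Schlag, C. D. Sogge, Local smoothing estimates related to the circular maximal theorem, *Math. Res. Lett.* 4 (1997).

[St] R. S. Strichartz, Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations, *Duke Math. J.* 44 (1977).

[YC] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.

[Z] E. Zimmermann, *On $L^p$-estimates for maximal averages over hypersurfaces not satisfying the transversality condition*, Ph.D. thesis, Kiel, 2014.
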